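# A short proof of the solvability of the $\bar\partial$-Neumann problem in the Sobolev topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fontana, Krantz and Peloso proved that the $\bar\partial$-Neumann problem for the $W^s$ inner product is uniquely solvable on smoothly bounded pseudoconvex domains. Their proof rests on Kohn's global regularity theorem. We derive their result, including the Sobolev solvability of $\bar\partial$ that they quote from Kohn, directly from Hörmander's $L^2$ theorem. The proof uses one convolution identity and a geometric series. It needs no boundary regularity theory and works unchanged on Lipschitz domains.

## 1. Introduction

Let $\Omega$ be a bounded domain in $\mathbb C^n=\mathbb R^d$, $d=2n$, and let $s$ be a positive integer. Write $W^s_q$ for the $(0,q)$-forms with coefficients in the Sobolev space $W^s(\Omega)$, with the inner product
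$$\langle f,g\rangle_s=\sum_{|J|=q}\ \sum_{|\alpha|\le s}\frac{|\alpha|!}{\alpha!}\int_\Omega D^\alpha f_J\,\overline{D^\alpha g_J}.$$
As in [FKP], $\bar\partial$ is the $W^s$-closure of the Cauchy–Riemann operator on forms smooth on $\overline\Omega$, and $\bar\partial^*$ is its adjoint for $\langle\cdot,\cdot\rangle_s$.

**Theorem 1.** *Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain with smooth, or merely Lipschitz, boundary. Let $s\ge1$ and $1\le q\le n$ be integers. For every $f\in W^s_q$ there is a unique $u\in W^s_q$ such that*
$$(\bar\partial\bar\partial^*+\bar\partial^*\bar\partial)u=f,\qquad u,\ \bar\partial u\in\operatorname{dom}\bar\partial^*,\qquad u,\ \bar\partial^*u\in\operatorname{dom}\bar\partial .$$
*Moreover $\|u\|_s\le c\|f\|_s$, with $c$ independent of $f$.*

For smooth boundary this is the main theorem of Fontana, Krantz and Peloso [FKP, Theorem 2.1]. All of its difficulty lies in the following statement.

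**Theorem 2.** *Under the same hypotheses, for every $f\in W^s_q$ with $\bar\partial f=0$ there is $v\in W^s_{q-1}$ with $\bar\partial v=f$ and $\|v\|_s\le C\|f\|_s$, where $C$ is independent of $f$.*

### Previous results

For smooth boundary, Theorem 2 is due to Kohn [K]. The proof of Theorem 1 in [FKP] quotes it and adds a Hilbert space argument. The simplest earlier proof of Theorem 2 for all $s$ that I know is the textbook form of Kohn's argument ([CS, §6.1], [St, §5.1]). Starting from the $L^2$ estimate with weight $e^{-t|z|^2}$, it proceeds as follows.

1. Construct the weighted $\bar\partial$-Neumann operator.
2. In boundary charts, commute $\bar\partial$ and its weighted adjoint with tangential derivatives that preserve the boundary condition.
3. Recover the normal derivatives from the equation, obtaining an a priori estimate.
4. Turn this into a genuine estimate, using elliptic regularization and the regularity theory of elliptic boundary problems.

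Harrington [Ha] extended the weighted method to boundaries of finite smoothness, for a range of $s$ that depends on the smoothness. Chakrabarti and Harrington [CH1] gave a different proof for $s=1$ and $C^{1,1}$ boundary, through a modified Morrey–Kohn–Hörmander identity on an annulus. In [CH2] they suggest that Sobolev estimates may hold on much wider classes of pseudoconvex domains, and note that very little is known.

### What is new

The contribution of this paper is a proof of Theorem 2 that starts from the same weighted $L^2$ theory and avoids all four steps. We solve $\bar\partial v_\alpha=D^\alpha f$ in $L^2$, separately for each $\alpha$. We then insert the $v_\alpha$ into a formula that reconstructs $f$ from its derivatives $D^\alpha f$. The result lies in $W^s$ by construction, and it solves $\bar\partial u=f$ up to an error that the weight makes small.

The boundary enters only through an interior cone condition. So the Lipschitz case, which I have not found in the literature, costs nothing extra.

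Apart from elementary Fourier analysis and Hilbert space theory, the only result used is the following.

**Theorem H** (Hörmander [H, Lemma 4.4.1], with weight $|z|^2/h$). *Let $\Omega\subset\mathbb C^n$ be bounded and pseudoconvex, $h>0$ and $q\ge1$. If $g$ is a $(0,q)$-form in $L^2(\Omega)$ with $\bar\partial g=0$, then there is a $(0,q-1)$-form $v$ with $\bar\partial v=g$ in the sense of distributions and*
$$\int_\Omega|v|^2e^{-|z|^2/h}\le 2h\int_\Omega|g|^2e^{-|z|^2/h}.$$

Theorem H assumes no boundary regularity and gives no Sobolev estimate for $v$.

The idea of absorbing errors by a strong Gaussian weight is Kohn's [K]. Reconstructing a function from its derivatives by kernels supported in a cone goes back to Sobolev and Calderón [C], and Lemma 3 is a version of their formula. Shi and Yao [SY] used related cone-supported antiderivatives, together with integral formulas, on strictly pseudoconvex domains. The smoothing argument in Section 4 is Friedrichs', and the formula for $u$ there is standard in the $L^2$ theory (see [St]).

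Sections 2–4 contain the complete proof. An appendix, not needed for Theorems 1 and 2, treats the non-integer $s$ mentioned in [FKP, Remark 2.2].

In Sections 2 and 3, $W^s$ and $\bar\partial$ are understood in the sense of distributions. Section 4 checks that this agrees with the definitions by closure in [FKP]. Derivatives and convolutions act on forms coefficientwise, and $k^r(x)=r^{-d}k(x/r)$ denotes the dilate of a kernel $k$.

## 2. Convolutions that stay inside the domain

By a *cone* we mean any compact convex subset of the closed unit ball of $\mathbb R^d$ that contains $0$ and has nonempty interior. If $k$ is supported in a cone, then so is $k^r$ for $0<r\le1$.

**Lemma 3.** *For every cone $\Gamma$ there are functions $k_\alpha\in L^1(\mathbb R^d)$, $|\alpha|\le s$, supported in $\Gamma$, such that*
$$\sum_{|\alpha|\le s}D^\alpha k_\alpha=\delta,\qquad |\hat k_\alpha(\xi)|\le C(1+|\xi|)^{-s}.$$

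*Proof.* Take $\phi\in C_c^\infty$ supported in $\Gamma/s$ with $\int\phi=1$. Put
$$a_0=\phi,\qquad a_l=\int_0^1(x_l\phi)^r\,dr\quad(1\le l\le d).$$
These are $L^1$ functions supported in $\Gamma/s$. For $l\ge 1$ we have $\hat a_l(\xi)=i\int_0^1(D_l\hat\phi)(r\xi)\,dr$. Since $\hat\phi$ is a Schwartz function and $\int_0^1(1+r|\xi|)^{-2}dr=(1+|\xi|)^{-1}$, all of $\hat a_0,\dots,\hat a_d$ are $O((1+|\xi|)^{-1})$. Also
$$\hat a_0(\xi)+\sum_{l=1}^d i\xi_l\,\hat a_l(\xi)=\hat\phi(\xi)-\int_0^1\frac{d}{dr}\hat\phi(r\xi)\,dr=\hat\phi(0)=1 .$$
Raise this identity to the power $s$ and expand. The result is $\sum_{|\alpha|\le s}(i\xi)^\alpha\hat k_\alpha=1$, where each $k_\alpha$ is a constant multiple of a convolution of $s$ functions from the list $a_0,\dots,a_d$. Such a convolution is supported in $\Gamma$, and its Fourier transform has the stated decay. ∎

Since $\Omega$ is bounded and Lipschitz, there are finitely many open sets $U_j$ covering $\overline\Omega$, and cones $\Gamma_j$, such that
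$$x-\Gamma_j\subset\Omega\qquad\text{for all }x\in\Omega_j:=\Omega\cap U_j .$$
Indeed, near a boundary point, write $\Omega$ in suitable orthonormal coordinates as $\{x_d>\psi(x')\}$, with $\psi$ having Lipschitz constant $L$. Then $\{y:L|y'|\le-y_d,\ |y|\le\rho\}$ works for small $\rho$. Near an interior point a small ball works.

Fix $\chi_j\in C_c^\infty(U_j)$ with $\sum_j\chi_j=1$ on $\Omega$. Let $k_{j\alpha}$ be the kernels of Lemma 3 for $\Gamma_j$.

For $g\in L^2(\Omega)$, let $k*g$ denote the convolution of $k$ with the extension of $g$ by zero. Suppose that $k\in L^1$ is supported in $\Gamma_j$, that $Q$ is $D^\alpha$ or $\bar\partial$, and that $g,Qg\in L^2(\Omega)$. Then
$$Q(k*g)=k*Qg\quad\text{on }\Omega_j. \tag{1}$$
To see this, pair both sides with a test function in $\Omega_j$. Its convolution with $k(-\,\cdot)$ is a test function in $\Omega$, so (1) reduces to the definition of $Qg$.

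## 3. Proof of Theorem 2

Let $0<h\le1$ and $w=e^{-|z|^2/h}$. Put
$$\|g\|_w^2=\int_\Omega|g|^2w,\qquad [g]=\sum_{|\beta|\le s}\|(hD)^\beta g\|_w .$$
For each fixed $h$, the norm $[\,\cdot\,]$ is equivalent to $\|\cdot\|_s$. In this section the constants $C$ do not depend on $h$.

**Step 1. The kernels gain $s$ derivatives, uniformly in $h$.** We claim that
$$[k_{j\alpha}^h*g]\le C\|g\|_w\qquad\text{for all }g\in L^2(\Omega). \tag{2}$$
For $|\beta|\le s$ let $Tg=(hD)^\beta(k^h_{j\alpha}*g)$. The Fourier multiplier of $T$ is $(ih\xi)^\beta\hat k_{j\alpha}(h\xi)$. By Lemma 3 and Plancherel's theorem, $T$ has norm at most $C$ on $L^2(\mathbb R^d)$.

On a ball $B(a,h)$, $Tg$ depends only on the restriction of $g$ to $B(a,2h)$. On $\Omega\cap B(a,2h)$ the weight $w$ varies by a factor of at most $e^{8R}$, where $R=\sup_\Omega|z|$. Hence
$$\int_{\Omega\cap B(a,h)}|Tg|^2w\le C\int_{\Omega\cap B(a,2h)}|g|^2w .$$
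Integrating over $a\in\mathbb R^d$ gives $\|Tg\|_w^2\le 2^dC\|g\|_w^2$, which proves (2).

**Step 2. Small local solutions.** Let $f\in W^s_q$ be $\bar\partial$-closed. For $|\alpha|\le s$, the form $(hD)^\alpha f$ is $\bar\partial$-closed and lies in $L^2$. Theorem H gives forms $v_\alpha$ with
$$\bar\partial v_\alpha=(hD)^\alpha f,\qquad \sum_\alpha\|v_\alpha\|_w\le\sqrt{2h}\,[f].$$
Set
$$u_j=\sum_{|\alpha|\le s}k_{j\alpha}^h*v_\alpha .$$
By (2), $u_j\in W^s_{q-1}$ and $[u_j]\le C\sqrt h\,[f]$. Dilating the identity of Lemma 3 gives $\sum_\alpha(hD)^\alpha k_{j\alpha}^h=\delta$. Using (1) twice, we get
$$\bar\partial u_j=\sum_\alpha k^h_{j\alpha}*(hD)^\alpha f=\sum_\alpha(hD)^\alpha(k^h_{j\alpha}*f)=f\qquad\text{on }\Omega_j .$$

**Step 3. Patch and iterate.** The form $u=\sum_j\chi_ju_j$ satisfies
$$\bar\partial u=f+\sum_j\bar\partial\chi_j\wedge u_j\qquad\text{on }\Omega .$$
By the Leibniz rule, multiplication by a fixed $C_c^\infty$ function is bounded for $[\,\cdot\,]$, uniformly in $h\le1$. Therefore
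$$[u]+[f-\bar\partial u]\le C\sqrt h\,[f].$$
Fix $h$ so small that $C\sqrt h\le\frac12$.

The error $f-\bar\partial u$ is again a $\bar\partial$-closed form in $W^s_q$, so we can repeat the construction. Starting from $f^{(0)}=f$, we obtain forms $u^{(\nu)}$ and $f^{(\nu+1)}=f^{(\nu)}-\bar\partial u^{(\nu)}$ with
$$[u^{(\nu)}]+[f^{(\nu+1)}]\le2^{-\nu-1}[f].$$
Then $v=\sum_{\nu\ge0}u^{(\nu)}$ converges in $W^s_{q-1}$, and it satisfies $\bar\partial v=f$ and $[v]\le[f]$. ∎

## 4. Proof of Theorem 1

**The two definitions of $\bar\partial$ agree.** Choose $\phi_j\in C_c^\infty$ supported in $\Gamma_j$ with $\int\phi_j=1$. For $u\in W^s$ and $0<\varepsilon\le1$, the form
$$A_\varepsilon u=\sum_j\chi_j\,(\phi_j^\varepsilon*u)$$
is smooth on $\overline\Omega$. By (1), $\phi_j^\varepsilon*u\to u$ in $W^s(\Omega_j)$ as $\varepsilon\to0$. Hence $A_\varepsilon u\to u$ in $W^s(\Omega)$. If also $\bar\partial u\in W^s$, then (1) and $\sum_j\bar\partial\chi_j=0$ give
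$$\bar\partial A_\varepsilon u=A_\varepsilon\bar\partial u+\sum_j\bar\partial\chi_j\wedge(\phi_j^\varepsilon*u)\longrightarrow\bar\partial u\quad\text{in }W^s. \tag{3}$$
Thus smooth forms are dense in $W^s$, and the closure of $\bar\partial$ is the distributional operator with domain $\{u\in W^s:\bar\partial u\in W^s\}$.

**Existence.** Work in the orthogonal sum of the spaces $W^s_0,\dots,W^s_n$. Let $P$ be the orthogonal projection onto the closed subspace $Z=\ker\bar\partial$. For $g$ of positive degree, let $Sg$ be the unique solution in $Z^\perp$ of $\bar\partial v=Pg$. Put $S=0$ in degree $0$. By Theorem 2, $S$ is a well-defined bounded linear operator, and it lowers the degree by one. Its definition gives
$$\bar\partial S=P\ \text{ in positive degrees},\qquad S\bar\partial=I-P\ \text{ on }\operatorname{dom}\bar\partial,\qquad S=SP .$$

The second identity shows that $S^*$ maps into $\operatorname{dom}\bar\partial^*$, with $\bar\partial^*S^*=I-P$. The third shows that $S^*$ maps into $Z$. Finally, $S$ maps into $Z^\perp$, and $Z^\perp\subset\ker\bar\partial^*$ because $\operatorname{ran}\bar\partial\subset Z$.

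Given $f\in W^s_q$, put
$$u=S^*Sf+SS^*f\in W^s_q .$$
By the facts just listed, $u\in\operatorname{dom}\bar\partial\cap\operatorname{dom}\bar\partial^*$, and
$$\bar\partial^*u=Sf\in\operatorname{dom}\bar\partial,\qquad \bar\partial u=S^*f\in\operatorname{dom}\bar\partial^* .$$
Hence $\bar\partial\bar\partial^*u+\bar\partial^*\bar\partial u=Pf+(I-P)f=f$, and $\|u\|_s\le2\|S\|^2\|f\|_s$.

**Uniqueness.** Suppose that $u$ solves the problem with $f=0$. Pairing the equation with $u$ gives $\bar\partial u=0$ and $\bar\partial^*u=0$. Then $u=\bar\partial Su$, so $\|u\|_s^2=\langle Su,\bar\partial^*u\rangle_s=0$. ∎

The particular form of the inner product was never used. Theorem 1 therefore holds for every equivalent Hilbert norm on the spaces $W^s_q$.

## Appendix. Non-integer orders

**Proposition 4.** *Theorems 1 and 2 hold for every real $s>0$, with any Hilbert norms defining the topology of the spaces $W^s_q$.*

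*Proof.* Fix an integer $m>s$. On a bounded Lipschitz domain, $W^s$ is the real interpolation space $(L^2,W^m)_{s/m,2}$. For $0<\varepsilon\le1$ put
$$J_\varepsilon(g)=\|g\|_0+\varepsilon^m\|g\|_m,\qquad K_\varepsilon(f)=\inf_{g\in W^m}\big(\|f-g\|_0+\varepsilon^m\|g\|_m\big).$$
We use two standard facts. First, $J_\varepsilon(g)$ is comparable to $\sum_{|\beta|\le m}\|(\varepsilon D)^\beta g\|_0$, uniformly in $\varepsilon$ [AF, Theorem 5.2]. Second, for fixed $h$ and $\varepsilon_\nu=2^{-\nu}h$, the discrete $K$- and $J$-methods [BL, §§3.1–3.3] give
$$\sum_{\nu\ge0}\varepsilon_\nu^{-2s}K_{\varepsilon_\nu}(f)^2\le C\|f\|_s^2,\qquad \Big\|\sum_{\nu\ge0} v_\nu\Big\|_s^2\le C\sum_{\nu\ge0}\varepsilon_\nu^{-2s}J_{\varepsilon_\nu}(v_\nu)^2. \tag{4}$$

*Solving at every scale.* Run Section 3 with $m$ in place of $s$. Keep the weight $e^{-|z|^2/h}$, but use any $\varepsilon\in(0,h]$ in place of $h$ in the derivatives, kernels and balls. The multipliers obey the same bound, the weight still varies by a factor of at most $e^{8R}$ on the smaller balls, and Theorem H is unchanged. So one fixed small $h$ works for all such $\varepsilon$. Thus every $\bar\partial$-closed $g\in W^m$ of positive degree has a solution of
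$$\bar\partial v=g,\qquad J_\varepsilon(v)\le CJ_\varepsilon(g), \tag{5}$$
with $C$ independent of $\varepsilon\in(0,h]$.

*Approximation by closed forms.* Choose the $\phi_j$ of Section 4 with vanishing moments of orders $1,\dots,m-1$. For example, take $\hat\phi_j=1-(1-\hat\psi_j)^m$, where $\psi_j\in C_c^\infty$ is supported in $\Gamma_j/m$ and has integral $1$. The seminorm
$$\|\phi_j^\varepsilon*f-f\|_{L^2(\Omega_j)}+\varepsilon^m\|\phi_j^\varepsilon*f\|_{W^m(\Omega_j)}$$
is at most $C\|f\|_0$ by Young's inequality. For $f\in W^m$ it is at most $C\varepsilon^m\|f\|_m$, by Taylor's formula and (1). Hence it is at most $CK_\varepsilon(f)$.

Now let $f\in W^s_q$ be $\bar\partial$-closed. Then
$$\bar\partial A_\varepsilon f=\sum_j\bar\partial\chi_j\wedge(\phi_j^\varepsilon*f)=\sum_j\bar\partial\chi_j\wedge(\phi_j^\varepsilon*f-f),$$
so $J_\varepsilon(\bar\partial A_\varepsilon f)\le CK_\varepsilon(f)$. Subtract from $A_\varepsilon f$ the solution of (5) for $g=\bar\partial A_\varepsilon f$ (zero if $q=n$). This gives a $\bar\partial$-closed form $F_\varepsilon\in W^m_q$ with
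$$\|f-F_\varepsilon\|_0+\varepsilon^m\|F_\varepsilon\|_m\le CK_\varepsilon(f).$$

*Summation.* Put $g_0=F_{\varepsilon_0}$ and $g_\nu=F_{\varepsilon_\nu}-F_{\varepsilon_{\nu-1}}$ for $\nu\ge1$. These forms are $\bar\partial$-closed, their sum is $f$ in $L^2$, and
$$J_{\varepsilon_0}(g_0)\le C\|f\|_0,\qquad J_{\varepsilon_\nu}(g_\nu)\le CK_{\varepsilon_{\nu-1}}(f).$$
Solve $\bar\partial v_\nu=g_\nu$ by (5) with $\varepsilon=\varepsilon_\nu$. By (4), $v=\sum_\nu v_\nu$ satisfies $\|v\|_s\le C\|f\|_s$, and $\bar\partial v=f$. This is Theorem 2.

Finally, let $\eta\in C_c^\infty(U_j)$. The operators $u\mapsto\eta\,(\phi_j^\varepsilon*u)$ are uniformly bounded on $L^2$ and on $W^m$, hence on $W^s$. They converge to multiplication by $\eta$ on the dense subspace $W^m$, hence strongly on $W^s$. So $A_\varepsilon u\to u$ and (3) hold in $W^s$, and the rest of Section 4 applies verbatim. ∎
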